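\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PG}{\mathrm{PG}(2,q)}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Almost all arcs in planes of odd order lie on a conic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A(q,k)$ count the $k$-element subsets of $\F_q^2$ with no three points on a line. Nenadov, improving a theorem of Roche-Newton and Warren, showed that $A(q,k)\le\binom{(1+\varepsilon)q}{k}$ for $k\ge C(\varepsilon)q^{1/2}(\log q)^{3/2}$. For prime $q$ we replace this bound with an asymptotic formula: once $k\ge Cq^{1/2}(\log q)^{3/2}$, almost all of these sets lie on a conic. The range is optimal up to a factor $\log q$.

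For all odd prime powers we prove the same formula when $k\ge q^{7/8}(\log q)^2$. It follows that for odd $q$ the total number of arcs in $\F_q^2$ is
\[
\left(\tfrac54+o(1)\right)q^52^q.
\]

The proofs combine containers with a robust form of Segre's envelope of tangents. In particular, we show that for prime $q$ a set of $(1-o(1))q$ points with $o(q^2)$ collinear triples has all but $o(q)$ of its points on a conic.
\end{abstract}

\section{Introduction}

\subsection{Basics}

Let $q$ be a power of a prime $p$. A set of points in $\F_q^2$, or in the projective plane $\PG$, is an \emph{arc} if no line contains three of its points. It is a \emph{$k$-arc} if it has $k$ points. We write $A(q,k)$ and $B(q,k)$ for the numbers of $k$-arcs in $\F_q^2$ and in $\PG$ respectively.

By a \emph{conic} we mean the $q+1$ rational points of a nonsingular conic. Subsets of conics are arcs, and five points lie on at most one conic. There are $q^5-q^2$ conics. Sorting them by their number of points at infinity shows that, for $k\ge5$, the number of $k$-arcs in $\F_q^2$ which lie on a conic is
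\[
A_0(q,k)=\frac{q^3(q-1)^2}{2}\binom{q+1}{k}+q^2(q^2-1)\binom qk+\frac{q^3(q^2-1)}{2}\binom{q-1}{k}.
\]
Let $N(q,k)$ be the number of $k$-arcs in $\PG$ which lie on no conic. For $k\ge5$,
\begin{equation}\label{trivial}
A_0(q,k)\le A(q,k)\le A_0(q,k)+N(q,k),\qquad B(q,k)=(q^5-q^2)\binom{q+1}{k}+N(q,k).
\end{equation}

Roche-Newton and Warren \cite{RW} proved that $A(q,k)\le\binom{q^{2-t+2\delta}}{k}$ when $k=q^t$ and $t\ge1/2+\delta$. Bhowmick and Roche-Newton \cite{BR} obtained $\binom{(1+\varepsilon)q}{k}$ for $t>2/3$. Chen, Liu, Nie and Zeng \cite{CLNZ} obtained $\binom{O(q)}{k}$ for $k\ge q^{1/2}(\log q)^2$. The strongest bound we know of is that of Nenadov \cite{N}:
\begin{equation}\label{nenadov}
A(q,k)\le\binom{(1+\varepsilon)q}{k}\qquad\text{for }k\ge C(\varepsilon)q^{1/2}(\log q)^{3/2}.
\end{equation}
For the total number of arcs, Lim, Nie and Zeng \cite{LNZ} proved the bound $2^{q+q^{2/3+o(1)}}$.

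\subsection{Counting $k$-arcs}

The bound \eqref{nenadov} leaves a gap of about $e^{\varepsilon k}$, and it does not say what a typical arc looks like. Our main result settles both points for prime $q$.

\begin{theorem}\label{thm:prime}
There are absolute constants $c,C>0$ such that, if $q$ is an odd prime and $k\ge Cq^{1/2}(\log q)^{3/2}$, then
\[
N(q,k)\le e^{-ck^2/q}\binom{q+1}{k}.
\]
In particular $A(q,k)=(1+o(1))A_0(q,k)$ and $B(q,k)=(1+o(1))q^5\binom{q+1}{k}$.
\end{theorem}

For other odd $q$ we reach the same conclusion in a shorter range.

\begin{theorem}\label{thm:odd}
There is an absolute constant $c>0$ such that, if $q$ is a sufficiently large odd prime power and $k\ge q^{7/8}(\log q)^2$, then
\[
N(q,k)\le e^{-ck/\sqrt q}\binom{q+1}{k}.
\]
In particular the asymptotic formulas of Theorem \ref{thm:prime} hold.
\end{theorem}

This range is enough to count all arcs.

\begin{theorem}\label{thm:total}
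For odd $q$, the number of arcs in $\F_q^2$ is $\left(\frac54+O(1/q)\right)q^52^q$. The proportion of them which lie on no conic is $e^{-\Omega(\sqrt q)}$.
\end{theorem}

The first step of the proof also sharpens the bounds of \cite{N} and \cite{LNZ} in every characteristic.

\begin{theorem}\label{thm:all}
For every sufficiently large prime power $q$ and every $k$,
\[
A(q,k)\le B(q,k)\le e^{28q^{1/2}(\log q)^{3/2}}\binom{q+2}{k}.
\]
\end{theorem}

\subsection{The threshold}

Not far below the range of Theorem \ref{thm:prime}, the opposite conclusion holds.

\begin{theorem}\label{thm:small}
If $q$ is odd and $7\le k\le\sqrt{3q\log q}$, then the proportion of $k$-arcs in $\PG$ which lie on a conic is $O((\log q)^{-1/2})$.
\end{theorem}

For prime $q$, the threshold for a typical $k$-arc to lie on a conic is thus located to within a factor $O(\log q)$. One would like to prove the formula for all odd $q$ and all $k\ge C\sqrt{q\log q}$, or to find out where it fails. We fall short of this in two ways.

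First, we could not remove the last factor $\log q$. Doing so seems to need information about arcs of size, say, $0.9q$, whose structure is not understood even for prime $q$; see \cite[Section 4.4]{G}. Second, for odd $q$ which are not prime we have no asymptotic formula between $q^{1/2}$ and $q^{7/8}$.

\subsubsection*{Notation}

Logarithms are natural, implied constants are absolute, and $q$ is always assumed to be sufficiently large. We put
\[
M=14q^{1/2}(\log q)^{3/2}.
\]
A \emph{tangent} or \emph{secant} of an arc is a line containing exactly one or two of its points respectively. An arc is \emph{complete} if no larger arc contains it. For $S\subset\PG$ and $a\in S$, let $\beta(a)$ be the number of $b\in S\setminus\{a\}$ such that the line $ab$ contains a third point of $S$. We write $\beta(S)=\sum_{a\in S}\beta(a)$. This is at most six times the number of collinear triples in $S$.

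\subsection{Containers, stability and Voloch's theorem}

The container method places every arc inside one of $e^M$ sets of size about $q$. A container which holds many arcs must have few collinear triples, and so we need to understand such sets.

Building on the work of Segre \cite{S}, Voloch \cite{V} proved that for prime $q$ an arc with more than $\frac{44}{45}q+\frac89$ points lies on a conic. This cannot be applied to our containers, which may have on the order of $q^2$ collinear triples. We prove the following robust version.

\begin{theorem}\label{thm:stab}
There is an absolute constant $\eta>0$ with the following property. Let $q$ be a sufficiently large prime, and let $S\subset\PG$ satisfy $|S|\ge(1-\eta)q$ and $\beta(S)\le\eta q^2$. Then some conic contains at least $0.98q$ points of $S$, and omits at most $3\beta(S)/(2q)$ points of $S$.
\end{theorem}

Theorem \ref{thm:stab} is false for square $q$, because of Kestenband's complete arcs of size $q-\sqrt q+1$ \cite{K}. To prove Theorem \ref{thm:odd} we therefore count the large complete arcs, without classifying them.

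\subsection{Counting MDS codes}

The generator matrices of $[n,3]_q$ MDS codes are the $3\times n$ matrices whose columns represent the points of an $n$-arc. So there are $n!(q-1)^nB(q,n)/|\mathrm{GL}_3(q)|$ such codes. Arcs on conics correspond to (possibly extended) generalised Reed--Solomon codes. Hence, for $n\le q+1$ in the range of Theorem \ref{thm:prime} or Theorem \ref{thm:odd}, almost every $[n,3]_q$ MDS code is of this type, and the number of these MDS codes is
\[
(1+o(1))(q-1)^{n-1}\frac{(q-2)!}{(q+1-n)!}.
\]

\subsection{The structure of the rest of this paper}

Section \ref{sec:cont} builds the containers and proves Theorem \ref{thm:all}. Section \ref{sec:env} attaches a curve with many rational points to any large set with few collinear triples. Section \ref{sec:curves} shows that over a prime field this curve is a conic, and that over any field of odd order there are few such curves. Theorems \ref{thm:stab}, \ref{thm:prime}, \ref{thm:odd} and \ref{thm:total} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:small} in Section \ref{sec:small}.

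\section{Containers and supersaturation}\label{sec:cont}

\subsection{The container lemma}

We use the algorithm of Kleitman and Winston \cite{KW} on the graph used by Nenadov \cite{N}, who in turn followed \cite{KLRS}. The edge count is essentially that of \cite{BR,N}. The only change is that we keep track of the excess of the container over $q+1$, rather than of its size.

\begin{lemma}\label{lem:cont}
There is a family $\cS$ of at most $e^M$ subsets of $\PG$, each of size at most $q+7\sqrt{q\log q}$, such that every arc is contained in a member of $\cS$.
\end{lemma}

\begin{proof}
Let $s=\lceil\sqrt{q\log q}\rceil$. Arcs with fewer than $s$ points will be their own containers. Given any other arc $K$, choose $T_0\subset K$ of size $s$. Join two points outside $T_0$ if the line through them meets $T_0$. Then $K\setminus T_0$ is an independent set of this graph.

Let $U$ be disjoint from $T_0$, with $|U|=u\ge q+2$. The $q+1$ lines through a point of $T_0$ partition $U$. By convexity they contain at least $u(u-q-1)/(2q+2)$ pairs from $U$. A line contains at most two points of $T_0$, so the graph induced on $U$ has average degree at least
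\begin{equation}\label{super}
\frac{s}{2q+2}(u-q-1).
\end{equation}

Start with $U=\PG\setminus T_0$ and $T_1=\emptyset$. While $|U|\ge q+2$, take the vertex $x$ of largest degree in $U$, breaking ties by a fixed order. If $x\notin K$, delete $x$ from $U$. If $x\in K$, move $x$ to $T_1$ and delete its neighbours from $U$. At the end, $K\subset T_0\cup T_1\cup U$, and we take this set as the container.

The excess $|U|-q-1$ starts below $q^2$. By \eqref{super}, each addition to $T_1$ multiplies it by at most $1-s/(2q+2)$. Hence $|T_1|\le1+4(q+1)(\log q)/s\le5s$, and the container has at most $q+1+6s$ points. The whole process can be replayed from $T_0$ and $T_1$, so there are at most $2(q^2+q+2)^{6s}\le e^M$ containers.
\end{proof}

Since $\binom{n+1}{k}\le(n+1)\binom nk$ for $k\le n$, we have
\begin{equation}\label{sum}
\sum_{S\in\cS}\binom{|S|}{k}\le e^{2M}\binom nk\qquad\text{for }n\in\{q+1,q+2\}\text{ and }k\le n.
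\end{equation}
No arc has more than $q+2$ points, so the case $n=q+2$ proves Theorem \ref{thm:all}. We also note that
\begin{equation}\label{smallcont}
\sum_{S\in\cS,\ |S|\le(1-\eta)q}\binom{|S|}{k}\le e^{M-\eta k}\binom{q+1}{k}\qquad(0<\eta<1).
\end{equation}

\subsection{Counting arcs inside a container}

\begin{lemma}\label{lem:janson}
Consider an $i$-uniform hypergraph with $n$ vertices, $m\ge1$ edges and maximum degree at most $\Delta$, in which two edges share at most one vertex. Let $1\le k\le n$ and $\theta=k/n$. The proportion of $k$-sets of vertices which contain no edge is at most
\[
2\exp\left(-\frac{m\theta^i}{1+i\Delta\theta^{i-1}}\right).
\]
\end{lemma}

\begin{proof}
Select each vertex independently with probability $\theta$. Janson's inequality \cite[Theorem 2.18]{JLR} says that the selected set contains no edge with probability at most $\exp(-\mu^2/\overline\Delta)$. Here $\mu=m\theta^i$, and $\overline\Delta$ is the sum of $\theta^{|E\cup E'|}$ over ordered pairs of intersecting or equal edges. Thus $\overline\Delta\le m\theta^i+mi\Delta\theta^{2i-1}$. The selected set has at most $k$ elements with probability at least $1/2$, and containing no edge is a decreasing property. The lemma follows.
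\end{proof}

\begin{lemma}\label{lem:bad}
Suppose that $2\sqrt q\le k\le|S|\le2q$ and $\beta(S)\ge\eta q^2>0$. Then the proportion of $k$-subsets of $S$ which are arcs is at most $2e^{-\eta k/144}$.
\end{lemma}

\begin{proof}
Take a maximal family of collinear triples of $S$, no two of which share a pair. On a line with $n\ge3$ points of $S$, each triple shares a pair with at most $3(n-2)$ triples, itself included. So the family has at least $n(n-1)/18$ members on this line, and at least $\beta(S)/18$ members in total. Apply Lemma \ref{lem:janson} with $\Delta=q$ and $\theta\ge k/(2q)\ge q^{-1/2}$.
\end{proof}

Let $q$ be odd. A point off a conic $Q$ lies on at least $(q-1)/2$ secants of $Q$. Hence, if $U\subset Q$ and $|U|\ge0.9q$, then
\begin{equation}\label{secants}
\text{every point outside $Q$ lies on at least $q/3$ secants of $U$.}
\end{equation}

\begin{lemma}\label{lem:off}
Let $q$, $Q$ and $U$ be as above, let $J$ be an arc of $j\ge1$ points disjoint from $Q$, and let $1\le l\le|U|$. The proportion of $l$-subsets $I\subset U$ for which $I\cup J$ is an arc is at most $2\exp(-\min\{jl^2/q,\,l\}/48)$.
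\end{lemma}

\begin{proof}
Join two points of $U$ if the line through them meets $J$. The maximum degree is at most $j$. By \eqref{secants} there are at least $jq/6$ edges, since a line contains at most two points of $J$. Apply Lemma \ref{lem:janson} with $\theta\ge l/(2q)$.
\end{proof}

\section{Sets with few collinear triples}\label{sec:env}

In this section $q$ is odd, $r$ is an integer with $1\le r\le\eta_0q$ for a sufficiently small absolute constant $\eta_0$, and $S\subset\PG$ satisfies
\begin{equation}\label{hyp}
|S|\ge q+2-r,\qquad\beta(S)\le rq.
\end{equation}
Put $t=q+2-|S|$. There are $q+1$ lines through each $a\in S$, so $\beta(a)\ge-t$. Together with \eqref{hyp} this gives $|t|\le r$.

Represent each point by a fixed vector in $\F_q^3$. We work in the dual plane over $\overline{\F}_q$, with coordinates $Z$. Its rational points are the lines of $\PG$, and a point $a$ becomes the line $a^*$ with equation $a\cdot Z=0$. For a point $P$ of the dual plane, let $n_P$ be the number of $a\in S$ with $P\in a^*$. Then
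\[
\beta(S)=\sum_{n_P\ge3}n_P(n_P-1).
\]
Put $w(P)=2-n_P$ if $P$ is rational, and $w(P)=0$ otherwise. Call a pair $\{a,b\}\subset S$ \emph{good} if $n_{a\times b}=2$. Different good pairs give different points $a\times b$. We write $I_P$ for intersection multiplicity at $P$.

\subsection{The lemma of tangents}

The next statement is Segre's lemma of tangents \cite{S}, with long secants appearing as poles. Versions which allow long secants were used by Blokhuis, Seress and Wilbrink \cite{BSW} and by Ball and Csajb\'ok \cite{BC}.

\begin{lemma}\label{lem:tan}
For each $a\in S$ there is a homogeneous rational function $f_a$ of degree $t$ on $a^*$, defined over $\F_q$, whose order at each $P\in a^*$ is $w(P)$. These functions can be chosen so that $f_a(a\times b)=-f_b(a\times b)\ne0$ for every good pair $\{a,b\}$.
\end{lemma}

\begin{proof}
Let $Z^{(q)}$ be the coordinatewise $q$-th power of $Z$. If $a\cdot Z=0$ then $a\cdot Z^{(q)}=0$, so $Z\times Z^{(q)}=\Lambda_a(Z)a$ for a scalar $\Lambda_a(Z)$. If $Z_0,Z_1$ is a rational basis of $a^\perp$ and $Z=xZ_0+yZ_1$, then
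\[
Z\times Z^{(q)}=(xy^q-x^qy)\,Z_0\times Z_1.
\]
So $\Lambda_a$ is a binary form of degree $q+1$ with a simple zero at each rational point of $a^*$. The function
\[
f_a(Z)=\Lambda_a(Z)\Big/\prod_{s\in S\setminus\{a\}}(s\cdot Z)
\]
therefore has the stated degree and orders.

For a good pair, take $Z_0=a\times b$ and choose $Z_1$ with $b\cdot Z_1=1$, so that $Z_0\times Z_1=-a$. At $Z=Z_0+yZ_1$ we have $\Lambda_a(Z)=y-y^q$ and $b\cdot Z=y$. Hence
\[
f_a(a\times b)=\prod_{s\in S\setminus\{a,b\}}\big(s\cdot(a\times b)\big)^{-1}.
\]
Exchanging $a$ and $b$ gives $f_b(b\times a)=(-1)^{|S|}f_a(a\times b)$. Finally $f_b(a\times b)=(-1)^tf_b(b\times a)$, and $|S|+t=q+2$ is odd.
\end{proof}

\subsection{Interpolation}

When $S$ is an arc, Segre showed that the functions $f_a^2$ are restrictions of one polynomial. In our setting we use a quotient of polynomials, in the spirit of the Berlekamp--Welch decoder and the bivariate test of Polishchuk and Spielman \cite{PS}.

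\begin{lemma}\label{lem:int}
There are coprime nonzero forms $F,G\in\F_q[Z]$ of degree $O(r)$, and a set $S_1\subset S$ with $|S\setminus S_1|\le q/1000+O(r)$, with the following property. For each $a\in S_1$, neither form vanishes identically on $a^*$, and $F=f_a^2G$ on $a^*$.
\end{lemma}

\begin{proof}
Start with $S_1=\{a\in S:\beta(a)\le1000r\}$, which omits at most $q/1000$ points of $S$. For $a\in S_1$ write $f_a=u_a/v_a$ with coprime binary forms. Then $\deg v_a\le\beta(a)\le1000r$.

Let $D=10^5r$ and choose $S_0\subset S_1$ of size $1.2D$. We look for forms $F$ and $G$, of degrees $D+2t$ and $D$, such that
\begin{equation}\label{node}
F(a\times b)=f_a(a\times b)^2G(a\times b)
\end{equation}
for every good pair $\{a,b\}\subset S_0$. By Lemma \ref{lem:tan}, each unordered pair gives one linear equation. There are at most $0.72D^2$ equations and more than $0.99D^2$ unknowns, so there is a solution $(F,G)\ne(0,0)$.

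For $a\in S_1$, the binary form $Fv_a^2-Gu_a^2$ on $a^*$ has degree less than $1.03D$. Also, $a$ forms a good pair with more than $1.1D$ elements $b\in S_0$. If $a\in S_0$, the form vanishes at all the corresponding points $a\times b$, and so it is zero. By Lemma \ref{lem:tan}, \eqref{node} now holds for every good pair with $a\in S_1$ and $b\in S_0$. The same argument then shows that the form is zero for every $a\in S_1$.

If one of $F,G$ were zero, the other would vanish on more lines than its degree. So both are nonzero. Divide them by their greatest common divisor, and remove from $S_1$ the at most $D$ points whose lines are components of that divisor. The identity persists on the remaining lines. If one of the new forms vanished on such a line then both would, contrary to coprimality.
\end{proof}

\subsection{The envelope}

Call a point of a plane curve \emph{ordinary} if it is rational and nonsingular and its tangent meets the curve there with multiplicity exactly two. Call a plane curve of degree $d\ge2$ \emph{rich} if it is defined over $\F_q$, is absolutely irreducible, and has at least $0.49dq$ ordinary points.

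\begin{lemma}\label{lem:env}
Under the hypotheses \eqref{hyp}, there is a rich curve $\Gamma$ of degree $d=O(r)$ with at least $0.49dq$ ordinary points whose tangents belong to $\{a^*:a\in S\}$. If $d=2$, then at least $0.98q$ points of $S$ lie on a conic.
\end{lemma}

\begin{proof}
Take $F$, $G$ and $S_1$ from Lemma \ref{lem:int}. Let $H$ be the product of the irreducible factors of $FG$ over $\overline{\F}_q$ which have odd multiplicity, and let $h=\deg H=O(r)$. For $a\in S_1$ we have $FG=(f_aG)^2$ on $a^*$. So for all $P\in a^*$,
\begin{equation}\label{parity}
I_P(H,a^*)\text{ is even},\qquad I_P(F,a^*)-I_P(G,a^*)=2w(P).
\end{equation}

\medskip\noindent\textbf{Step 1: $H$ is not constant.} Otherwise $F=F_1^2$ and $G=G_1^2$ over $\overline{\F}_q$, and $F_1=\pm f_aG_1$ on $a^*$ for each $a\in S_1$. At least $0.49q$ points of $S_1$ have the same sign, and they include at least $q^2/10$ good pairs. For such a pair, $f_aG_1=f_bG_1=-f_aG_1$ at $a\times b$. Thus $G$, and hence also $F$, vanishes at $a\times b$. But $F$ and $G$ have only $O(r^2)$ common zeros, a contradiction.

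\medskip\noindent\textbf{Step 2: a bound for each branch.} Let $\gamma$ be a branch of the curve $H=0$, with centre $P$ and multiplicity $\mu_\gamma$. It lies on exactly one of $F$ and $G$. Let $\rho(\gamma)$ be the order at $\gamma$ of the other one, and put $\sigma(\gamma)=\sum_{a\in S_1}\ord_\gamma(a^*)$. B\'ezout's theorem gives
\begin{equation}\label{bezout}
\sum_\gamma\sigma(\gamma)=h|S_1|,\qquad\sum_\gamma\rho(\gamma)=O(hr).
\end{equation}
We claim that, if $a\in S_1$ and $P\in a^*$, then
\begin{equation}\label{branch}
\ord_\gamma(a^*)\le\rho(\gamma)+2|w(P)|.
\end{equation}
Suppose that $\gamma$ lies on $F$; the other case is symmetric. Take affine coordinates with origin $P$ in which $a^*$ is $y=0$. Writing $G=G(x,0)+y\widetilde G(x,y)$ shows that $\rho(\gamma)\ge\min\{I_P(G,a^*),\ord_\gamma(a^*)\}$. On the other hand, \eqref{parity} gives
\[
\ord_\gamma(a^*)\le I_P(F,a^*)\le I_P(G,a^*)+2|w(P)|.
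\]
These two inequalities imply \eqref{branch}. From now on we only consider branches with $\sigma(\gamma)>0$. For these, $n_P\ge1$ and $|w(P)|\le n_P$.

\medskip\noindent\textbf{Step 3: singular points.} All lines through $P$ except one have order $\mu_\gamma$ at $\gamma$. So \eqref{branch} gives $\sigma(\gamma)\le3n_P\mu_\gamma+\rho(\gamma)$. The sum of $\mu_\gamma$ over the branches at $P$ is the multiplicity $\mu_P$ of $H$ at $P$. Since $H$ is reduced, $\sum_P\mu_P(\mu_P-1)\le h(h-1)$, and so $\sum_{P\text{ singular}}\mu_P^2\le2h^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sing}
\sum_{P\text{ singular}}n_P\mu_P\le4h^2+\Big(\sum_{n_P\ge3}n_P^2\Big)^{1/2}(2h^2)^{1/2}=O(h\sqrt{rq}).
\end{equation}

\medskip\noindent\textbf{Step 4: nonsingular points.} Let $P$ be a nonsingular point of $H$. By \eqref{parity}, any line $a^*$ through $P$ with $a\in S_1$ is the tangent at $P$. So there is exactly one such $a$, and $\sigma(\gamma)=I_P(H,a^*)\ge2$. We apply \eqref{branch} in four cases.
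\begin{itemize}
\item If $w(P)=0$, then $\sigma(\gamma)\le\rho(\gamma)$.
\item If $w(P)=1$ and $\rho(\gamma)\ge1$, then $\sigma(\gamma)\le3\rho(\gamma)$.
\item If $w(P)=1$ and $\rho(\gamma)=0$, then $\sigma(\gamma)=2$, and $P$ is an ordinary point with tangent $a^*$. Let $n$ be the number of these points.
\item If $w(P)<0$, then $\sigma(\gamma)\le\rho(\gamma)+2(n_P-1)$. Here $n_P-1$ is the number of $s\in S\setminus S_1$ with $P\in s^*$. Such a line $s^*$ is not the tangent at $P$, so it is not a component of $H$, and it contains at most $h$ points of $H$. The terms $2(n_P-1)$ therefore sum to at most $2h|S\setminus S_1|$.
\end{itemize}

Summing over all branches and using \eqref{bezout} and \eqref{sing}, we get
\[
h|S_1|\le2n+2h|S\setminus S_1|+O(h\sqrt{rq}).
\]
Since $\eta_0$ is small, it follows that $n\ge0.49hq$.

Some irreducible component $\Gamma$ of $H$, of degree $d$, contains at least $0.49dq$ of these $n$ points. Its Frobenius conjugate is a component of $H$ through the same nonsingular points, so $\Gamma$ is defined over $\F_q$. Since $\Gamma$ has ordinary points, $d\ge2$. If $d=2$ then, as $q$ is odd, the tangents of $\Gamma$ at different points are different, and they correspond to points of the dual conic. This proves the last assertion.
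\end{proof}

\section{Curves with many points}\label{sec:curves}

In this section $q$ is odd.

\subsection{The St\"ohr--Voloch bound}

Let $X$ be a nonsingular, absolutely irreducible projective curve of genus $g$ over $\F_q$. Consider a base-point-free linear series on $X$, defined over $\F_q$, of dimension $n$ and degree $\delta$. At a point $P$, its members vanish to $n+1$ different orders $j_0(P)<\dots<j_n(P)$. At all but finitely many points these are the same numbers $0=\epsilon_0<\dots<\epsilon_n\le\delta$, called the \emph{orders} of the series. We use the following results of St\"ohr and Voloch \cite[Sections 1 and 2]{SV}.
\begin{enumerate}
\item[(a)] $\epsilon_i\le j_i(P)$ for all $i$ and $P$.
\item[(b)] If $p\nmid\binom{\epsilon_i}{l}$, then $l$ is an order.
\item[(c)] $n|X(\F_q)|\le2g(\epsilon_1+\dots+\epsilon_n)+(q+n)\delta$.
\item[(d)] Let $\phi=(\phi_0,\dots,\phi_n)$ be functions spanning the series, and let $D^{(i)}$ denote the Hasse derivatives with respect to a separating variable $\tau$. The orders are the $i$ for which $D^{(i)}\phi$ is not in the span, over the function field, of the $D^{(l)}\phi$ with $l<i$.
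\end{enumerate}
Part (c) is a weakening of their main bound, in which $2g-2$ multiplies the sum of a subsequence of the orders.

The next lemma follows Voloch \cite{V}; see also \cite[Section 3]{GPTU}.

\begin{lemma}\label{lem:sv}
Let $\Gamma$ be a rich curve of degree $3\le d\le q/2000$ and geometric genus $g$. Then $\Gamma$ has at most $0.51dq$ ordinary points. The series cut out by conics has orders $0,1,2,3,4,\nu$, where $\nu$ is a power of $p$ and
\begin{equation}\label{nu}
g\nu\ge\frac{dq}{15},\qquad\frac{2q}{15d}\le\nu\le2d.
\end{equation}
In particular, $q$ is not prime and $d\ge\sqrt{q/15}$.
\end{lemma}

\begin{proof}
We work on the normalisation $X$ of $\Gamma$, and use $2g\le d^2$. At an ordinary point, lines vanish to orders $0,1,2$, so products of two lines vanish to orders $0,\dots,4$. By (a), the series of lines has orders $0,1,2$. Then (c) gives $2|X(\F_q)|\le3d^2+(q+2)d$, which proves the first claim.

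The series of conics has dimension $5$ and degree $2d$. By (a), its orders are $0,1,2,3,4,\nu$ with $5\le\nu\le2d$. Now (c) gives
\[
2.45dq\le2g(10+\nu)+2d(q+5),
\]
so $6g\nu\ge0.4dq$. This implies \eqref{nu}, and in particular $\nu>200$.

Let $p^i$ be the largest power of $p$ dividing $\nu$. By Lucas' theorem and (b), $\nu-p^i$ is an order. If $\nu\ne p^i$, this order lies in $[\nu/2,\nu)$, which is impossible. So $\nu$ is a power of $p$. Since $1<\nu<q$, the number $q$ is not prime.
\end{proof}

\subsection{Counting rich curves}

We need Castelnuovo's bound, which holds in every characteristic \cite{R}, \cite[Chapter 7]{HKT}. It implies that an irreducible nondegenerate curve of degree $\delta$ in $\mathbb P^n$, with $n\ge2$, has geometric genus at most $\delta^2/(2n-2)$.

\begin{lemma}\label{lem:count}
For $3\le d\le q/2000$, the number of rich curves of degree $d$ is at most $\exp(O(d^4q^{-2}\log q))$.
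\end{lemma}

\begin{proof}
Let $\Gamma$, $g$ and $\nu$ be as in Lemma \ref{lem:sv}. By \eqref{nu}, $g\ge q/30\ge d$. Let $x,y$ be the affine coordinate functions on $\Gamma$, and let $\phi=(1,x,y,x^2,xy,y^2)$. We will show that $\Gamma$ is almost determined by six polynomials with few coefficients.

\medskip\noindent\textbf{Step 1: the osculating conic.} The argument in this step goes back to Garcia and Voloch \cite{GV}. By (d), there is a nonzero vector $\omega\in\F_q(\Gamma)^6$, unique up to scaling, with $\omega\cdot D^{(i)}\phi=0$ for $0\le i\le4$. Moreover, this equation then holds for all $i<\nu$. Scale $\omega$ so that one coordinate is $1$.

We show by induction that $D^{(l)}\omega=0$ for $1\le l<\nu$. Applying $D^{(l)}$ to the equation with index $i\le4$, and using the inductive hypothesis, gives
\[
D^{(l)}\omega\cdot D^{(i)}\phi+\binom{l+i}{i}\,\omega\cdot D^{(l+i)}\phi=0.
\]
The second term vanishes if $l+i<\nu$. It also vanishes if $l+i\ge\nu$, because $p$ then divides the binomial coefficient. So $D^{(l)}\omega$ is a multiple of $\omega$. It has a zero where $\omega$ has a $1$, so it is zero.

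The common kernel of $D^{(1)},\dots,D^{(\nu-1)}$ consists of the $\nu$-th powers. Hence $\omega_j=z_j^\nu$ for functions $z_j\in\F_q(\Gamma)$, one of which is $1$, and
\begin{equation}\label{osc}
\sum_{j=0}^5z_j^\nu\phi_j=0.
\end{equation}

Each $\omega_j$ is, up to sign, a ratio of $5\times5$ minors of the matrix $(D^{(i)}\phi_j)_{i\le4}$. Let $E$ be the divisor cut out by the line at infinity. If all the $\phi_j$ are multiplied by a function, the minors are multiplied by its fifth power. If $\tau$ is replaced by $\tau'$, they are multiplied by $(d\tau/d\tau')^{10}$. So each nonzero minor $W$ satisfies $\operatorname{div}W+10\operatorname{div}(d\tau)+10E\ge0$. It follows that $\omega_j$ has at most $10(2g-2)+10d\le30g$ poles, counted with multiplicity. Thus $z_j$ has at most $\kappa=30g/\nu$ poles.

\medskip\noindent\textbf{Step 2: relations of low degree.} Put $v=\lceil5d^2/g\rceil$ and $u=\lceil v\kappa/d\rceil$. By \eqref{nu} and $\nu>200$,
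\begin{equation}\label{uv}
v\le\frac{6d^2}{g}\le\frac{90d\nu}{q}<\nu,\qquad u\le\frac{182d}{\nu}<d,\qquad u^2v=O\Big(\frac{d^4}{\nu\cdot g\nu}\Big)=O\Big(\frac{d^4}{q^2}\Big).
\end{equation}
Fix $j$, and suppose that the functions $x^iy^{i'}z_j^l$, with $i+i'\le u$ and $l\le v$, are linearly independent. They include $1,x,y$, so they map $\Gamma$ birationally onto a nondegenerate curve in $\mathbb P^n$, where $2n-2\ge u^2v$. This curve has degree at most $ud+v\kappa\le2ud$. Castelnuovo's bound gives $g\le4d^2/v<g$, a contradiction.

So there is a nonzero polynomial $R_j(X,Y,Z_j)$ over $\F_q$, of degree at most $u$ in $(X,Y)$ and at most $v$ in $Z_j$, with $R_j(x,y,z_j)=0$. For an index with $z_j=1$ we take $R_j=Z_j-1$. Since $u<d$, the leading coefficient of $R_j$ as a polynomial in $Z_j$ does not vanish identically on $\Gamma$. By \eqref{uv}, there are $\exp(O(d^4q^{-2}\log q))$ possibilities for $(\nu,R_0,\dots,R_5)$.

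\medskip\noindent\textbf{Step 3: recovering the curve.} Fix these data. Let $V\subset\mathbb A^8$ be defined over $\overline{\F}_q$ by the equations
\[
R_0=\dots=R_5=0,\qquad\sum_jZ_j^\nu\phi_j(X,Y)=0,
\]
together with the condition that the six leading coefficients are nonzero. The projection of $V$ to the $(X,Y)$-plane has finite fibres.

Suppose that a component of $V$ dominates the plane. Its generic point gives elements $\zeta_j$ of degree at most $v<\nu$ over $\overline{\F}_q(X,Y)$, one of which is $1$, with $\sum_j\zeta_j^\nu\phi_j(X,Y)=0$. Each $\zeta_j^{\nu/p}$ is separable over this field. The derivations $\partial_X$ and $\partial_Y$ extend to the separable closure, where they kill the $p$-th powers $\zeta_j^\nu$. As $p$ is odd, differentiating the relation up to twice shows that all the $\zeta_j$ vanish. This is a contradiction.

So $V$ has dimension at most one. By \eqref{osc}, the generic point of $\Gamma$ lifts to $V$, and hence $\Gamma$ is the closure of the projection of a component of $V$. By B\'ezout's inequality, the number of components is at most the product of the degrees of the seven equations, which is $q^{O(1)}$. Since $d^4/q^2\ge1/225$, this factor is absorbed in the stated bound.
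\end{proof}

\subsection{Large complete arcs}

Let $K$ be an arc of size $q+2-t\ge2t+2$. Segre's theorem \cite{S} (see also \cite{BL} and \cite[Theorem 2.1]{GPTU}) provides a curve of degree $2t$ in the dual plane which meets each line $a^*$, $a\in K$, exactly in the tangents at $a$.

If a point $x\notin K$ lies on more than $2t$ tangents, then $x^*$ is a component of this curve. Every line $xa$ is then a tangent, so $K\cup\{x\}$ is an arc. Therefore, if $K$ is complete and $t\le q/100$,
\begin{equation}\label{complete}
\text{every point outside $K$ lies on at least $0.45q$ secants of $K$.}
\end{equation}
If $K'$ is a different complete arc, apply this to a point of $K'\setminus K$. Each of these secants contains a point of $K\setminus K'$, so
\begin{equation}\label{overlap}
|K\cap K'|\le0.6q.
\end{equation}

\begin{lemma}\label{lem:complete}
There are absolute constants $c_0>0$ and $0<\eta_1\le1/100$ with the following property. For $1\le t\le\eta_1q$, the number of complete arcs of size $q+2-t$ which are not conics is at most $\exp(O(t^4q^{-2}\log q))$. There are no such arcs if $t<c_0\sqrt q$.
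\end{lemma}

\begin{proof}
Let $K$ be such an arc. Apply Lemma \ref{lem:env} with $S=K$ and $r=t$ to get a rich curve $\Gamma$ of degree $d=O(t)$. We choose $\eta_1$ small enough that the lemma applies and $d\le q/2000$. Conics are complete arcs, so \eqref{overlap} rules out $d=2$. Lemma \ref{lem:sv} now gives $t\ge c_0\sqrt q$, and Lemma \ref{lem:count} leaves $\exp(O(t^4q^{-2}\log q))$ possibilities for $\Gamma$.

Suppose that $K$ and $K'$ give the same curve $\Gamma$. It has at most $0.51dq$ ordinary points, so at least $0.47dq$ of them have a tangent $a^*$ with $a\in K\cap K'$. A line is tangent to $\Gamma$ at no more than $d/2$ points. So $|K\cap K'|\ge0.94q$, and $K=K'$ by \eqref{overlap}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

An arc in a plane of odd order has at most $q+1$ points, so we assume that $k\le q+1$. The asymptotic formulas in Theorems \ref{thm:prime} and \ref{thm:odd} follow from \eqref{trivial} and the bounds on $N(q,k)$.

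\subsection{Proof of Theorem \ref{thm:stab}}

\begin{proof}
Apply Lemma \ref{lem:env} with $r=\lceil\eta q\rceil+2$. If $\eta$ is small enough, the resulting curve has degree at most $q/2000$. Since $q$ is prime, Lemma \ref{lem:sv} shows that the degree is $2$. So some conic $Q$ contains at least $0.98q$ points of $S$. By \eqref{secants}, every $x\in S\setminus Q$ has $\beta(x)\ge2q/3$. Hence $|S\setminus Q|\le3\beta(S)/(2q)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prime}}

\begin{proof}
Let $\eta$ be as in Theorem \ref{thm:stab}, and let $C$ be large in terms of $\eta$. The inequality $Cq^{1/2}(\log q)^{3/2}\le k\le q+1$ then forces $q$ to be large. Call a family of $k$-arcs \emph{negligible} if it has at most $e^{-\Omega(k^2/q)}\binom{q+1}{k}$ members. Since $k\ge CM/14$ and $k\ge k^2/(2q)$, a bound of $e^{2M-\Omega(k)}\binom{q+1}{k}$ is enough for this.

Take the family $\cS$ from Lemma \ref{lem:cont}. The arcs in containers with $|S|\le(1-\eta)q$ are negligible by \eqref{smallcont}. The arcs in containers with $\beta(S)\ge\eta q^2$ are negligible by Lemma \ref{lem:bad} and \eqref{sum}.

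For each remaining container $S$, Theorem \ref{thm:stab} gives a conic $Q_S$ with $|S\cap Q_S|\ge0.98q$. As $|S|\le1.01q$, we have $|S\setminus Q_S|\le|S|/32$. It remains to count the $k$-arcs $K\subset S$ with $j:=|K\setminus Q_S|\ge1$. Put $j_0=k/(10^4\log q)$.

\medskip\noindent\textbf{Case 1: $j>k/2$.} The proportion of $k$-subsets of $S$ with this property is at most $2^k32^{-k/2}\le2^{-k}$. By \eqref{sum}, these arcs are negligible.

\medskip\noindent\textbf{Case 2: $j_0<j\le k/2$.} Here $jk^2/q\ge k$. Fix $J=K\setminus Q_S$, and apply Lemma \ref{lem:off} with $U=S\cap Q_S$ and $l=k-j\ge k/2$. At most a proportion $2e^{-k/200}$ of the $l$-subsets of $U$ form an arc with $J$. Summing over $J$, there are at most $2e^{-k/200}\binom{|S|}{k}$ such arcs in $S$. By \eqref{sum}, these too are negligible.

\medskip\noindent\textbf{Case 3: $1\le j\le j_0$.} We count these arcs without using the containers. There are at most $q^5$ choices for the conic, and at most $(2q^2)^j$ for the points outside it. Apply Lemma \ref{lem:off} with $U$ equal to the whole conic, and use $\binom{q+1}{k-j}\le(q+1)^j\binom{q+1}{k}$. For a given $j$, the number of arcs is at most
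\[
q^{9j}\exp\left(-\frac1{200}\min\Big\{\frac{jk^2}{q},k\Big\}\right)\binom{q+1}{k}.
\]
Since $j\le j_0$ and $k^2/q\ge C^2(\log q)^3$, we have $9j\log q\le\frac1{400}\min\{jk^2/q,k\}$. So this number is at most $e^{-k^2/(800q)}\binom{q+1}{k}$. There are at most $q$ values of $j$, and these arcs are negligible as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:odd}}

\begin{proof}
Let $\eta=\eta_1/5$, with $\eta_1$ as in Lemma \ref{lem:complete}. Discard the containers $S\in\cS$ which have $|S|\le(1-\eta)q$ or contain at least $\eta q$ disjoint collinear triples. By \eqref{sum}, \eqref{smallcont} and Lemma \ref{lem:janson} with $\Delta=1$, the number of $k$-arcs in these containers is at most
\begin{equation}\label{err1}
e^{2M}\left(e^{-\eta k}+2e^{-\eta k^3/(32q^2)}\right)\binom{q+1}{k}.
\end{equation}

From each remaining $S$, delete the points of a maximal family of disjoint collinear triples. This leaves an arc with at least $(1-4\eta)q$ points, which we extend to a complete arc $K_S$. Then $|K_S|=q+2-t$ with $t\le\eta_1q$, and $|K_S\setminus S|\le\eta_1q$.

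By \eqref{complete}, a point $x\in S\setminus K_S$ is collinear with at least $q/3$ disjoint pairs from $S\cap K_S$. An arc containing $x$ contains none of these pairs. So, by Lemma \ref{lem:janson} and \eqref{sum}, the number of $k$-arcs which lie in a remaining $S$ but not in $K_S$ is at most
\begin{equation}\label{err2}
4q\,e^{2M-k^2/(36q)}\binom{q+1}{k}.
\end{equation}
As $k^2/q\ge q^{3/4}$ and $k^3/q^2\ge q^{5/8}$, both \eqref{err1} and \eqref{err2} are at most $e^{-q^{0.6}}\binom{q+1}{k}$.

Every other arc counted by $N(q,k)$ lies in some $K_S$ which is not a conic. Let $m_t$ be the number of such arcs $K_S$ of size $q+2-t$. By Lemmas \ref{lem:cont} and \ref{lem:complete}, $m_t=0$ for $t<c_0\sqrt q$, and
\[
m_t\le\min\left\{e^M,\ \exp(O(t^4q^{-2}\log q))\right\}.
\]
We claim that $m_t\le e^{tk/(4q)}$. If $t\ge4Mq/k$, this follows from the first bound. Otherwise it follows from the second, because $k^4\ge q^{7/2}(\log q)^8$ gives
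\[
\frac{t^3\log q}{q^2}=O\left(\frac{q^{5/2}(\log q)^{11/2}}{k^3}\right)=o\left(\frac kq\right).
\]
For $t\ge c_0\sqrt q$ we also have $\binom{q+2-t}{k}\le e^{-tk/(2q)}\binom{q+1}{k}$. Therefore
\[
N(q,k)\le\Big(2e^{-q^{0.6}}+\sum_{c_0\sqrt q\le t\le\eta_1q}e^{-tk/(4q)}\Big)\binom{q+1}{k}\le e^{-ck/\sqrt q}\binom{q+1}{k}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:total}}

\begin{proof}
There are $2^{o(q)}$ sets with fewer than $q^{7/8}(\log q)^2$ points. By Theorem \ref{thm:odd} and the binomial theorem,
\[
\sum_kN(q,k)\le2^{o(q)}+\big(1+e^{-c/\sqrt q}\big)^{q+1}\le2^qe^{-\Omega(\sqrt q)}.
\]
On the other hand,
\[
\sum_{k\ge5}A_0(q,k)=\Big(q^3(q-1)^2+q^2(q^2-1)+\tfrac14q^3(q^2-1)\Big)2^q-O(q^9).
\]
The theorem follows from \eqref{trivial}.
\end{proof}

\section{Counting smaller arcs}\label{sec:small}

\begin{proof}[Proof of Theorem \ref{thm:small}]
A conic has $q(q-1)/2$ internal points, and the secants through an internal point split the conic into $(q+1)/2$ pairs. Choose a conic, an internal point, and $k-1$ points of the conic from different pairs. The result is a $k$-arc which lies on no conic. Since $k\ge7$ and two conics share at most four points, different choices give different arcs. Hence
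\[
\frac{N(q,k)}{(q^5-q^2)\binom{q+1}{k}}\ge\frac{q(q-1)}{2}\cdot\frac{k}{q+2-k}\prod_{i=0}^{k-2}\frac{q+1-2i}{q+1-i}=(1+o(1))\frac{qk}{2}e^{-k^2/(2q)}.
\]
The function $ke^{-k^2/(2q)}$ is log-concave, so its minimum on $[7,\sqrt{3q\log q}]$ is attained at an endpoint. The right-hand side is therefore $\Omega(\sqrt{\log q})$ throughout this range.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} S. Ball and B. Csajb\'ok, On sets of points with few odd secants, arXiv:1711.10876.
\bibitem{BL} S. Ball and M. Lavrauw, Planar arcs, arXiv:1705.10940.
\bibitem{BR} K. Bhowmick and O. Roche-Newton, Counting arcs in $\F_q^2$, arXiv:2209.03064.
\bibitem{BSW} A. Blokhuis, \'A. Seress and H. A. Wilbrink, On sets of points in $\PG$ without tangents, \emph{Mitt. Math. Sem. Giessen} 201 (1991).
\bibitem{CLNZ} Y. Chen, X. Liu, J. Nie and J. Zeng, Random Tur\'an and counting results for general position sets over finite fields, arXiv:2309.07744.
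\bibitem{GV} A. Garcia and J. F. Voloch, Wronskians and linear independence in fields of prime characteristic, \emph{Manuscripta Math.} 59 (1987).
\bibitem{GPTU} M. Giulietti, F. Pambianco, F. Torres and E. Ughi, On large complete arcs: odd case, arXiv:math/9905037.
\bibitem{G} B. Green, Approximate algebraic structure, arXiv:1404.0093.
\bibitem{HKT} J. W. P. Hirschfeld, G. Korchm\'aros and F. Torres, \emph{Algebraic Curves over a Finite Field}, Princeton University Press, 2008.
\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{K} B. C. Kestenband, Unital intersections in finite projective planes, \emph{Geom. Dedicata} 11 (1981).
\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982).
\bibitem{KLRS} Y. Kohayakawa, S. J. Lee, V. R\"odl and W. Samotij, The number of Sidon sets and the maximum size of Sidon sets contained in a sparse random set of integers, \emph{Random Structures Algorithms} 46 (2015).
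\bibitem{LNZ} J. Lim, J. Nie and J. Zeng, Evasive sets, twisted varieties, and container-clique trees, arXiv:2507.07594.
\bibitem{N} R. Nenadov, The number of arcs in $\F_q^2$ of a given cardinality, arXiv:2410.21818.
\bibitem{PS} A. Polishchuk and D. A. Spielman, Nearly-linear size holographic proofs, \emph{Proc. 26th ACM Symposium on Theory of Computing} (1994).
\bibitem{R} J. Rathmann, The uniform position principle for curves in characteristic $p$, \emph{Math. Ann.} 276 (1987).
\bibitem{RW} O. Roche-Newton and A. Warren, Arcs in $\F_q^2$, arXiv:2003.03656.
\bibitem{S} B. Segre, Introduction to Galois geometries, \emph{Atti Accad. Naz. Lincei Mem.} 8 (1967).
\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, Weierstrass points and curves over finite fields, \emph{Proc. London Math. Soc.} 52 (1986).
\bibitem{V} J. F. Voloch, Arcs in projective planes over prime fields, \emph{J. Geom.} 38 (1990).
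\end{thebibliography}

\end{document}
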